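\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{de}[thm]{Definition}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\sVec}{sVec}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\1{\mathbf 1}\def\h{\mathfrak h}
\def\AA{\mathcal A}\def\BB{\mathcal B}\def\CC{\mathcal C}\def\DD{\mathcal D}
\def\EE{\mathcal E}\def\FF{\mathcal F}\def\KK{\mathcal K}\def\LL{\mathcal L}
\def\MM{\mathcal M}\def\OO{\mathcal O}\def\TT{\mathcal T}\def\XX{\mathcal X}
\def\YY{\mathcal Y}\def\ZZ{\mathcal Z}
\def\ot{\otimes}\def\bo{\boxtimes}\def\ol{\overline}\def\ha{\frac12}

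\begin{document}
\begin{center}
{\Large\bf Lagrangian subcategories and vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $\CC$ be a nondegenerate braided finite tensor category over $\C$ with a Lagrangian subcategory, which need not be semisimple or Tannakian. It is proved that $\CC$ is braided equivalent to the module category of a strongly finite vertex operator algebra with weights in $\ha\Z$. If $\CC$ is semisimple, the algebra can be chosen rational with integral weights. Thus every minimal modular extension of a super-Tannakian fusion category comes from a holomorphic vertex operator superalgebra. Moreover, every ribbon structure on $\CC$ is realized by a simple, self-contragredient, $C_2$-cofinite, $\Z$-graded vertex operator algebra. Conversely, a strongly finite $\Z$-graded vertex operator algebra whose module category has a Lagrangian subcategory is an orbifold of symplectic fermions tensored with a holomorphic superalgebra.
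\end{abstract}

\section{Introduction}

This paper concerns the reconstruction problem, which asks which nondegenerate braided finite tensor categories are the module categories $\CC_V$ of $C_2$-cofinite vertex operator algebras $V$. We solve it for the categories $\CC$ having a Lagrangian subcategory. It is shown that every such $\CC$ is braided equivalent to $\CC_V$ for a strongly finite $V$ with weights in $\ha\Z$ (Theorem \ref{main}). If $\CC$ is semisimple, $V$ can be taken rational and $\Z$-graded (Theorem \ref{ss}). Any ribbon structure on $\CC$ comes from a self-contragredient $\Z$-graded algebra, which need not be of CFT type (Theorem \ref{ribbon}). We also determine the structure of all strongly finite $\Z$-graded algebras whose module category has a Lagrangian subcategory (Theorem \ref{converse}).

Two recent theorems let us work with arbitrary finite groups and without semisimplicity. Finite orbifolds preserve $C_2$-cofiniteness \cite{Ri}, and the module category of a strongly finite algebra is rigid \cite{Mc3}.

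We now explain the results and their background. A tensor subcategory $\LL$ of $\CC$ is \emph{Lagrangian} if it equals its centralizer. In other words, $\CC$ is a minimal nondegenerate extension of the symmetric category $\LL$. By \cite{De}, $\LL$ is the representation category $\Rep(G\ltimes W,z)$ of a finite supergroup. Here $G$ is a finite group, $z\in G$ is central with $z^2=1$, and $W$ is a $G$-module on which $z$ acts as $-1$.

When $z=1$, the category $\CC$ is a twisted double $\ZZ(\Vect_G^\alpha)$. Evans and Gannon \cite{EGa} realized all twisted doubles by conformal nets. They also realized them by vertex operator algebras for solvable $G$, and for general $G$ subject to the regularity of orbifolds, which is now known. Dong, Ng and Ren \cite{DNR2} showed that tensor products of holomorphic algebras realize the group law on these extensions defined by Lan, Kong and Wen \cite{LKW}. When $\LL=\sVec$, there are sixteen extensions and they come from free fermions \cite{Ki,BGH,DNR1}. When $G=\langle z\rangle$ and $W\neq0$, Gelaki and Sebbag \cite{GS} found sixteen extensions again, among them the symplectic fermion category \cite{Ab,Ru}. To our knowledge the general case was open, even for $W=0$. That case asks whether every anomaly of a finite symmetry of a fermionic theory occurs in a holomorphic superalgebra.

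The proof has three steps. We first treat the semisimple case. After pulling back to a larger finite group, the crossed extension underlying $\CC$ agrees with one coming from free fermions, and the enlargement can be undone by a conformal extension. The use of inflation to remove cohomology classes goes back, in this context, to \cite{EGa}. Next we show that two minimal extensions of a braided finite tensor category with semisimple M\"uger center differ by a \emph{semisimple} category with a Lagrangian subcategory. This extends the transitivity theorem of \cite{LKW}. Hence if one minimal extension is realized, so are all the others (Theorem \ref{transfer}). Finally, a theorem of Etingof and Gelaki \cite{EGe} shows that $\CC$ and the module category of a suitable symplectic fermion orbifold are minimal extensions of the same category.

Half-integral weights cannot be avoided in general. Of the sixteen categories of \cite{GS} with given $W\ne0$, only the symplectic fermion category comes from a strongly finite $\Z$-graded algebra (Corollary \ref{sixteen}).

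The sections are arranged as follows. Sections 2 and 3 review superalgebras and finite tensor categories. Section 4 recalls the link between them and proves a positivity lemma. The three steps above occupy Sections 5, 6 and 7. Section 8 deals with ribbon structures, and Section 9 with the converse.

\section{Vertex operator superalgebras}

A vertex operator superalgebra $A=A_{\bar0}\oplus A_{\bar1}$ has a weight grading $A=\bigoplus_{n\in\ha\Z}A_n$ which is bounded below, with $\dim A_n<\infty$. We impose no relation between weight and parity. A vertex operator algebra is one with $A_{\bar1}=0$. It is \emph{$\Z$-graded} if all its weights are integers. Modules are grading-restricted generalized modules, and morphisms are even.

We say that $A$ is of \emph{CFT type} if $A_n=0$ for $n<0$ and $A_0=\C\1$. A simple $A$ is \emph{holomorphic} if every module is a direct sum of copies of $A$ and of its parity reversal. A vertex operator algebra $V$ is \emph{strongly finite} if it is simple and of CFT type, $L(1)V_1=0$, and $\bigoplus_{n\in\Z}V_n$ is $C_2$-cofinite.

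We need three families of examples. For a finite group $H$, let $N_H$ be the tensor product of copies of the lattice algebra $V_{E_8}$ indexed by $H$. It is holomorphic, and $H$ acts faithfully by permuting the factors. For $1\ne g\in H$, the $g$-twisted modules have positive weights \cite{BDM}.

Let $K_\nu$ be the even part of the superalgebra of $\nu$ free fermions. It is a conformal extension of $L(\ha,0)^{\ot\nu}$. Changing the sign of one fermion gives an automorphism $r$ which fixes this subalgebra pointwise. For even $\nu$, it interchanges the two half-spin modules.

Let $\h$ be a symplectic vector space, regarded as odd. The symplectic fermion superalgebra $SF(\h)$ is generated by odd fields of weight one with
\begin{equation}\label{sf}
[a_m,b_n]=m\langle a,b\rangle\delta_{m+n,0}\qquad(a,b\in\h).
\end{equation}
The group $Sp(\h)$ acts on it, and $SF(\h)_{\bar0}$ is strongly finite \cite{Ab}. By the Stone--von Neumann theorem, a lower bounded graded representation of \eqref{sf} has the form
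\begin{equation}\label{svn}
SF(\h)\ot\Omega,
\end{equation}
where $\Omega$ is the subspace killed by the positive modes. The zero modes make $\Omega$ a $\bigwedge\h$-module (cf. \cite{Ab,Ru}).

\section{Finite tensor categories}

We follow \cite{EGNO}. All tensor categories are finite and defined over $\C$. Tensor subcategories are full and closed under subquotients. We write $d(\cdot)$ for the Frobenius--Perron dimension, $\bo$ for the Deligne product and $\ZZ(\cdot)$ for the Drinfeld center. For braided $\CC$, we write $\ol\CC$ for $\CC$ with the reverse braiding, and $\DD'$ for the centralizer of $\DD\subset\CC$. If $B$ is a commutative algebra in $\CC$, then $\CC_B$ and $\CC_B^0$ are its categories of modules and of local modules. When $B$ is simple we call $\CC_B^0$ a \emph{condensation} of $\CC$.

Part (1) of the following theorem is from \cite{Sh}. Parts (2) and (3) are from \cite{SY}, combined with the exactness of simple algebras \cite{CSZ}.

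\begin{thm}\label{cat} Let $\CC$ be a braided tensor category.
\begin{enumerate}
\item[\rm(1)] If $\CC$ is nondegenerate, then $\ZZ(\CC)\cong\CC\bo\ol\CC$, and every tensor subcategory $\DD$ satisfies $d(\DD)d(\DD')=d(\CC)$ and $\DD''=\DD$.
\item[\rm(2)] If $B$ is a simple commutative algebra in $\CC$, then $\CC_B$ is a tensor category of dimension $d(\CC)/d(B)$. If $\CC$ is nondegenerate, then $\CC_B^0$ is nondegenerate of dimension $d(\CC)/d(B)^2$, and $\ZZ(\CC_B)\cong\CC\bo\ol{\CC_B^0}$.
\item[\rm(3)] Let $F:\CC\to\TT$ be a central tensor functor with right adjoint $R$. Then $B=R(\1)$ is a simple commutative algebra, and the image of $F$ is equivalent to $\CC_B$, with $F$ as the free module functor.
\end{enumerate}
\end{thm}

Here the image consists of the subquotients of the objects $F(X)$, and $F$ is \emph{surjective} if its image is $\TT$. Taking centralizers in $\ZZ(\TT)$ gives the following.

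\begin{coro}\label{cond} Let $\ZZ(\TT)\cong\AA\bo\ol\BB$, and suppose that the forgetful functor $\AA\to\TT$ is surjective, with right adjoint $R$. Then $\BB\cong\AA_{R(\1)}^0$.
\end{coro}

Let $(G,z)$ be as in the introduction, and let $\h$ be a $G$-module on which $z=-1$. Then $\Rep(G\ltimes\h,z)$ is the symmetric category of finite dimensional $G$-equivariant $\bigwedge\h$-supermodules on which $z$ acts as the parity. Its semisimple objects form the fusion subcategory $\Rep(G,z)$. Every finite symmetric tensor category has this form \cite{De}.

\begin{de} A symmetric fusion subcategory $\EE$ of a nondegenerate category $\CC$ is \emph{almost Lagrangian} if every simple object of $\EE'$ lies in $\EE$.
\end{de}

\begin{lem}\label{almost} Let $\CC$ be nondegenerate.
\begin{enumerate}
\item[\rm(1)] If $\EE$ is a symmetric fusion subcategory, then the projective cover of $\1$ lies in $\EE'$. In particular, $\CC$ is semisimple if $\EE$ is Lagrangian.
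\item[\rm(2)] The semisimple objects of a Lagrangian subcategory form an almost Lagrangian subcategory.
\end{enumerate}
\end{lem}

\begin{proof} Let $\LL=\Rep(G\ltimes W,z)$ be a symmetric subcategory. Its coend $\int^{L}L^*\ot L$ is the function algebra $\OO=\OO(G)\ot\bigwedge W^*$ with the adjoint action, and $\OO(G)$ is the coend of $\Rep(G,z)$. By the hexagon axioms, the morphisms
$$(1\ot{\rm ev}_L)\circ(c_{L^*,X}c_{X,L^*}\ot1):X\ot L^*\ot L\to X$$
make every $X\in\CC$ an $\OO$-module, naturally in $X$. We have $X\in\LL'$ if and only if the augmentation ideal $I$ acts as zero.

(1) Take $\LL=\EE$. The invariant idempotent $\delta_1\in\OO(G)$ gives a natural idempotent $p_X$ with image in $\EE'$, and $p_\1=1$. On the projective cover $P$ of $\1$ it is therefore nonzero. As $P$ is indecomposable, $p_P=1$. If $\EE'=\EE$, then $P=\1$, so $\CC$ is semisimple.

(2) Let $\LL=\LL'$, and let $X$ be a simple object centralizing $\Rep(G,z)$. Some power $I^n$ lies in the ideal generated by the augmentation ideal of $\OO(G)$, so $XI^n=0$. Thus $XI\ne X$, and $XI=0$. Hence $X$ is a simple object of $\LL'=\LL$.
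\end{proof}

Suppose now that $\h$ has a $G$-invariant symplectic form, with inverse $t\in\h\ot\h$. Let $\FF(G,z,\h)$ be the tensor category $\Rep(G\ltimes\h,z)$ with its symmetry multiplied by $e^{t/2}$. Any two invariant symplectic forms on $\h$ are related by a $G$-automorphism. So this braided category depends only on $(G,z)$ and the $G$-module $\h$.

\begin{prop}\label{quasi} If $\EE\cong\Rep(G,z)$ is almost Lagrangian, this equivalence extends to a braided equivalence $\EE'\cong\FF(G,z,\h)$. The module $\h$ is determined by $\Hom_G(\h,E)\cong\Ext^1_{\EE'}(\1,E)$ for $E\in\EE$.
\end{prop}

\begin{proof} The squared braiding of any two simple objects of $\EE'$ is trivial. By the main theorem of \cite{EGe}, a braided category of exponential growth with this property is the Drinfeld category of a supergroup with Lie superalgebra $\mathfrak g$ and a nilpotent invariant element $t\in S^2\mathfrak g$. The braiding is the symmetry times $e^{t/2}$, and the associator is a Drinfeld associator evaluated at $t_{12},t_{23}$.

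Since $\EE'$ is finite, the supergroup is $G_1\ltimes\h$ with $G_1$ finite and $\mathfrak g=\h$ odd. So $t_{12}$ and $t_{23}$ commute, and the associator is trivial. The semisimple objects form $\EE$, so uniqueness of super fiber functors identifies $G_1$ with $G$, compatibly with $z$. The M\"uger center consists of the modules killed by the support of $t$ in $\h$. It equals $\EE'\cap\EE''=\EE$, so $t$ is nondegenerate. The formula for $\Ext^1$ holds because $\bigwedge\h$ is the projective cover of $\1$.
\end{proof}

\section{Tensor categories of modules}

We write $\CC_V$ for the category of $V$-modules. For $\Z$-graded $V$ its twist is $e^{2\pi iL(0)}$. We use the following known results.

\begin{thm}\label{voa}
\begin{enumerate}
\item[\rm(1)] If $V$ is strongly finite and $\Z$-graded, then $\CC_V$ is a nondegenerate ribbon finite tensor category {\rm\cite{Hu,Mc3}}. For any finite $G\subset\Aut(V)$, the algebra $V^G$ is strongly finite {\rm\cite{Mi,Ri}}, and $\CC_{V^G}$ is semisimple if $\CC_V$ is {\rm\cite{Mc2}}.
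\item[\rm(2)] If $\CC_V$ and $\CC_U$ are finite vertex tensor categories and $\CC_U$ is semisimple, then $\CC_{V\ot U}\cong\CC_V\bo\CC_U$ {\rm\cite{CKM2}}.
\item[\rm(3)] Let $V$ be simple and $\Z$-graded, with finite vertex tensor category $\CC_V$. Its conformal superalgebra extensions $A$ are the commutative superalgebras in $\CC_V$ whose twist has square one. If $A$ is even, then $\CC_A\cong(\CC_V)^0_A$ as braided categories, compatibly with $e^{2\pi iL(0)}$ {\rm\cite{HKL,CKM1}}.
\item[\rm(4)] Let $A$ be a simple superalgebra and $G\subset\Aut(A)$ a finite group containing the parity automorphism $z$. Suppose that $V=A^G$ is strongly finite and $\Z$-graded. Then induction identifies $\CC_V$ with the braided category of $G$-equivariant twisted $A$-modules on which $z$ acts as the parity. The modules $A\ot E$ form a subcategory $\EE\cong\Rep(G,z)$ {\rm\cite{Mc1,Mc2}}.
\end{enumerate}
\end{thm}

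In (4), the monodromy of a $g$-twisted module with $A\ot E$ is given by the action of $g$ on $E$. So $\EE'$ is the category of equivariant untwisted modules. Every $A$-module is a direct summand of an equivariant one. We also recall that finite length modules over a strongly finite $\Z$-graded algebra are $C_2$-cofinite \cite{ABD}, so its conformal extensions are $C_2$-cofinite.

\begin{lem}\label{positive} Let $V$ be strongly finite and $\Z$-graded, and let $\EE\cong\Rep(G,z)$ be a symmetric fusion subcategory of $\CC_V$. Then $(V,\EE)$ arises as in Theorem \ref{voa}(4) from a superalgebra $A$ of CFT type with $L(1)A_1=0$. In particular, every simple object of $\EE$ other than $V$ has lowest weight in $\ha\Z_{>0}$.
\end{lem}

\begin{proof} A ribbon twist has square one on a symmetric subcategory. So the regular algebra $\OO(G)\in\EE$, graded by $z$, is a simple superalgebra extension $A$ of $V$. Right translations give a faithful action of $G$ with $A^G=V$, and $(A\ot E)^G\cong E$ for $E\in\EE$.

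Let $\epsilon:A\to V\to V_0=\C$ be the invariant projection, and let $h\le0$ be the lowest weight of $A$. The product followed by the projection to $V$ is a nondegenerate pairing in $\CC_V$, so it identifies $A$ with its contragredient. Hence $(a,b)=\epsilon(a_{2h-1}b)$ is a nondegenerate $G$-invariant form on $A_h$.

Suppose that $h<0$. For $u^1,\dots,u^4\in A_h$, the rational function
$$f=\epsilon\big(Y(u^1,x_1)Y(u^2,x_2)Y(u^3,x_3)Y(u^4,x_4)\1\big)$$
is homogeneous of degree $-4h$. As no weight is below $h$, only powers $x^n$ with $n\ge-h$ occur in $Y(u^i,x)u^j$. So $f$ is a polynomial vanishing to order at least $-h$ on each of the six diagonals. Since $-6h>-4h$, we get $f=0$.

Now choose bases of $A_h$ with $(a^i,b^j)=\delta_{ij}$. The series $\sum_iY(a^i,x)b^i$ has coefficients in $V$, so its leading term is $(\dim A_h)x^{-2h}\1$. Sum $f$ over the quadruples $(a^i,b^i,a^j,b^j)$ and expand in $x_1-x_2$ and $x_3-x_4$. The leading term is $(\dim A_h)^2(x_1-x_2)^{-2h}(x_3-x_4)^{-2h}\neq0$, a contradiction.

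Thus $h=0$, and $A_0$ is a finite dimensional supercommutative algebra under $a_{-1}b$. An idempotent is killed by the derivation $L(-1)$. It is therefore central in $A$, and so is a scalar. Hence $A_0$ is local. Its augmentation is $G$-invariant and must equal $\epsilon$. Then the nondegenerate form $\epsilon(a_{-1}b)=\epsilon(a)\epsilon(b)$ has rank one, and $A_0=\C\1$. Finally, $L(1):A_1\to\C\1$ is $G$-invariant and vanishes on $V_1$, so it is zero.
\end{proof}

Call $U$ \emph{positive} if it is strongly finite and $\Z$-graded, $\CC_U$ is semisimple, and every irreducible module other than $U$ has positive lowest weight. Such $U$ is rational \cite{Mc2}, and the categorical dimensions in $\CC_U$ are positive \cite{DLN}. Let $\mathbf P$ be the class of braided categories equivalent to $\CC_U$ for a positive $U$.

\begin{lem}\label{classP} Tensor products and simple even conformal extensions of positive algebras are positive. The class $\mathbf P$ is closed under Deligne products and condensations, and it contains $\ZZ(\Vect_H)$ for every finite group $H$.
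\end{lem}

\begin{proof} The claim for products is clear. Let $U$ be positive and $B$ a simple commutative algebra in $\CC_U$. Since dimensions are positive, $B$ has trivial twist \cite{Sc}. For an irreducible $B$-module $M$ we have $\Hom_U(U,M)=\Hom_B(B,M)$. So $U$ occurs once in $B$ and in no other irreducible $B$-module, and $B$ is positive.

The algebra $N_H^H$ is positive by Theorem \ref{voa}(1), (4). By \cite[Theorems 6.2 and 7.1]{DNR2}, there is $\alpha\in H^3(H,\C^\times)$ such that the diagonal orbifold $(N_H^{\ot n})^H$ has module category $\ZZ(\Vect_H^{\alpha^n})$ for every $n$. This orbifold extends $(N_H^H)^{\ot n}$, so it is positive. Take $n=|H|$.
\end{proof}

\section{Crossed extensions and the semisimple case}

Let $\KK$ be a nondegenerate braided fusion category and $H$ a finite group. An \emph{$H$-extension} of $\KK$ will mean a faithfully graded braided $H$-crossed fusion category $\XX=\bigoplus_{g\in H}\XX_g$ with $\XX_1=\KK$. Its equivariantization $\XX^H$ is nondegenerate of dimension $|H|^2d(\KK)$. Every nondegenerate braided fusion category containing $\Rep(H)$ arises in this way \cite{DGNO}. A homomorphism $\pi:\Gamma\to H$ of finite groups gives a $\Gamma$-extension $\pi^*\XX=\bigoplus_{\gamma}\XX_{\pi(\gamma)}$.

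\begin{lem}\label{pull}
\begin{enumerate}
\item[\rm(1)] If $\pi$ is injective, then $(\pi^*\XX)^\Gamma$ is a condensation of $\XX^H$.
\item[\rm(2)] If $\pi$ is surjective, then $\XX^H$ is a condensation of $(\pi^*\XX)^\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof} Let $\TT=\XX^\Gamma$, where $\Gamma$ acts through $\pi$. Both categories map to $\TT$. Let $X\in(\pi^*\XX)^\Gamma$, $Y\in\TT$ and $Z\in\XX^H$. The crossed braiding followed by the equivariant structure of the second factor gives isomorphisms
$$X_\gamma\ot Y\to Y\ot X_\gamma\quad(\gamma\in\Gamma),\qquad Y_g\ot Z\to Z\ot Y_g\quad(g\in H).$$
The first family is a half-braiding for $X$, and the inverse of the second is one for $Z$. On $X\ot Z$ the two families agree, so these central objects centralize each other. We obtain a braided functor
$$(\pi^*\XX)^\Gamma\bo\ol{\XX^H}\to\ZZ(\TT).$$
It is fully faithful because its source is nondegenerate. Both sides have dimension $(|\Gamma||H|d(\KK))^2$, so it is an equivalence.

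If $\pi$ is injective, then $Y$ is a summand of the restriction of its induction to $H$. So $\XX^H\to\TT$ is surjective. If $\pi$ is surjective, then $Y$ is a quotient of the image of $\bigoplus_\gamma Y_{\pi(\gamma)}\in(\pi^*\XX)^\Gamma$. Both claims now follow from Corollary \ref{cond}.
\end{proof}

\begin{lem}\label{kill} Let $\XX$ and $\YY$ be $H$-extensions of $\KK$ inducing the same homomorphism $H\to\Aut^{br}(\KK)$. Then $\pi^*\XX\cong\pi^*\YY$ for some surjection $\pi:\Gamma\to H$ of finite groups.
\end{lem}

\begin{proof} We first recall that, for $n\ge2$ and a finite module $M$, every class in $H^n(H,M)$ dies after inflation to some finite group (cf. \cite{EGa,Ta}). For $n=2$, use the extension defined by the class. For $n>2$, embed $M$ in a finite coinduced module with quotient $M'$. The class then comes from $H^{n-1}(H,M')$, and inflation commutes with connecting maps. The same holds for $\C^\times$, since every class comes from a finite group of roots of unity.

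By \cite[Theorem 7.12]{ENO}, $H$-extensions of $\KK$ are classified by maps from $BH$ to the classifying space of the Picard categorical 2-group of $\KK$. The nontrivial homotopy groups of this space are $\pi_1=\Aut^{br}(\KK)$, the finite group $\pi_2$ of invertible objects, and $\pi_3=\C^\times$. Our two maps agree on $\pi_1$. The first obstruction to a homotopy lies in $H^2(H,\pi_2)$, and we kill it by inflation to a finite group $H_1$. The remaining obstruction lies in $H^3(H_1,\C^\times)$, and a second inflation kills it.
\end{proof}

\begin{thm}\label{ss} Let $\MM$ be a nondegenerate braided fusion category with a Lagrangian subcategory $\EE\cong\Rep(G,z)$. Then $\MM\in\mathbf P$. More precisely, there is a holomorphic superalgebra $A$ of CFT type, with a faithful action of $G$, such that $z=e^{2\pi iL(0)}$ is the parity, $A^G$ is positive, and $\CC_{A^G}\cong\MM$ compatibly with the embeddings of $\Rep(G,z)$.
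\end{thm}

\begin{proof} Put $H=G/\langle z\rangle$. Since $\Rep(H)\subset\MM$, we have $\MM=\XX^H$ for an $H$-extension $\XX$ of a category $\KK$ of dimension $|\langle z\rangle|^2$.

If $z=1$, then $\KK=\Vect$. In this case put $\nu=0$ and $K=\C$. Otherwise $\KK$ has dimension $4$ and contains an $H$-stable copy of $\sVec$, the image of $\EE$. By the sixteen-fold way \cite{Ki,BGH,DNR1}, we may take $\KK=\CC_K$ with $K=K_\nu$, the odd object being the odd part of the free fermions. For odd $\nu$, $\KK$ is an Ising category and has no nontrivial autoequivalence \cite[Appendix B]{DGNO}. For even $\nu$, $\KK$ is pointed, so a braided autoequivalence is determined by its action on simple objects. If it preserves $\sVec$, it is trivial or is induced by $r$. In all cases the homomorphism $H\to\Aut^{br}(\KK)$ is induced by an action of $H$ on $K$ which fixes $L(\ha,0)^{\ot\nu}$.

The diagonal action of $H$ on $K\ot N_H$ is faithful. Its twisted modules form an $H$-extension $\YY$ of $\KK$ which induces the same homomorphism as $\XX$. The algebra $(K\ot N_H)^H$ extends $L(\ha,0)^{\ot\nu}\ot N_H^H$, so $\YY^H\in\mathbf P$.

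Choose $\pi:\Gamma\to H$ as in Lemma \ref{kill}. The $(H\times\Gamma)$-extension $\YY\bo\Vect_\Gamma$ has equivariantization $\YY^H\bo\ZZ(\Vect_\Gamma)\in\mathbf P$. Its restriction to the graph of $\pi$ is $\pi^*\YY\cong\pi^*\XX$. Lemma \ref{pull}(1) gives $(\pi^*\XX)^\Gamma\in\mathbf P$, and Lemma \ref{pull}(2) gives $\MM\in\mathbf P$.

Write $\MM=\CC_U$ with $U$ positive, and take $A$ from Lemma \ref{positive}. It is holomorphic because $\EE'=\EE$. Since dimensions are positive, the twist on $\Rep(G,z)$ is the action of $z$. So $z=e^{2\pi iL(0)}$ on $A$.
\end{proof}

\section{Minimal extensions}

Let $\FF$ be a braided tensor category whose M\"uger center $\EE$ is semisimple. A \emph{minimal extension} of $\FF$ is a nondegenerate category $\CC$ containing $\FF$ as a tensor subcategory with $\FF'=\EE$. Then $d(\CC)=d(\FF)d(\EE)$. The construction of $\MM$ below is that of \cite{LKW}, where $\FF$ is semisimple.

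\begin{prop}\label{diff} Let $\CC$ and $\CC_0$ be minimal extensions of $\FF$. There are a nondegenerate braided fusion category $\MM$, with a Lagrangian subcategory $\Phi(\EE)\cong\EE$, and a simple commutative algebra
$$B\cong\bigoplus_{Y\in\Irr(\EE)}Y\bo\Phi(Y)^*$$
in $\CC_0\bo\MM$, such that $\CC\cong(\CC_0\bo\MM)^0_B$.
\end{prop}

\begin{proof} The tensor product $\FF\bo\ol\FF\to\FF$ is a surjective central functor. By Theorem \ref{cat}(3) it gives a simple commutative algebra $L$ with $d(L)=d(\FF)$. Regard $L$ as an algebra in $\DD=\CC\bo\ol{\CC_0}$, and put $\TT=\DD_L$ and $\MM=\DD_L^0$. Then
$$d(\TT)=d(\FF)d(\EE)^2,\qquad d(\MM)=d(\EE)^2,\qquad \ZZ(\TT)\cong\CC\bo\ol{\CC_0}\bo\ol\MM.$$

Define $\Phi:\CC_0\to\TT$ by $\Phi(X)=(\1\bo X)\ot L$. The image of a morphism $\1\bo X\to L$ has the form $\1\bo X_1$ with $X_1\in\FF$, and $\Hom(\1\bo X_1,L)=\Hom(X_1,\1)$ by the definition of $L$. Thus $\Hom_\TT(\Phi(X),\1)=\Hom(X,\1)$. By Theorem \ref{cat}(3), $\Phi$ is an equivalence onto a tensor subcategory.

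We claim that $\Phi(Y)\in\MM$ if and only if $Y\in\EE$. If $Y\in\EE$, then $\1\bo Y$ centralizes $L$, so $\Phi(Y)$ is local. Conversely, suppose that $\Phi(Y)$ underlies an object $M\in\ol\MM\subset\ZZ(\TT)$, and let $X\in\FF$. The central objects $X\bo\1$ and $\1\bo X$ have isomorphic images in $\TT$, and both centralize $M$. So their half-braidings with $\Phi(Y)$ agree, both being inverse to the half-braiding of $M$. Since $X\bo\1$ centralizes $\1\bo Y$, so does $\1\bo X$. Hence $Y\in\FF'=\EE$.

The symmetric subcategory $\Phi(\EE)$ of $\MM$ is Lagrangian because $d(\MM)=d(\EE)^2$. By Lemma \ref{almost}(1), $\MM$ is semisimple.

Let $B$ be the algebra associated to the central functor $\Psi:\ol{\CC_0}\bo\ol\MM\to\TT$. For $X\in\CC_0$ and simple $M\in\MM$ we have
$$\Hom(X\bo M,B)=\Hom_\TT(\Phi(X),M^*).$$
If this space is nonzero, the simple object $M^*$ is a quotient of $\Phi(X)$. Then $M^*\cong\Phi(Y)$ with $Y\in\Irr(\EE)$ by the claim, and the space is $\Hom(X,Y)$. Since $\MM$ is semisimple, this gives the stated decomposition of $B$.

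Thus $d(B)=d(\EE)$, and the image of $\Psi$ has dimension $d(\CC_0)d(\MM)/d(\EE)=d(\TT)$. So $\Psi$ is surjective. Apply Corollary \ref{cond} and reverse the braidings.
\end{proof}

\begin{thm}\label{transfer} Let $V_0$ be strongly finite and $\Z$-graded, and let $\EE$ be a symmetric fusion subcategory of $\CC_{V_0}$. Then every minimal extension $\CC$ of $\EE'$ is braided equivalent to $\CC_V$, where $V$ is a strongly finite conformal extension of $V_0\ot U$ for some positive $U$.
\end{thm}

\begin{proof} Apply Proposition \ref{diff} with $\CC_0=\CC_{V_0}$. By Theorem \ref{ss}, $\MM\cong\CC_U$ with $U$ positive. The algebra $B$ lies in the symmetric fusion subcategory $\EE\bo\Phi(\EE)$ of $\CC_{V_0\ot U}$. By Lemma \ref{positive}, its summands with $Y\ne\1$ have weights in $\ha\Z_{>0}$. By Theorem \ref{voa}(3), $B$ is a simple vertex operator algebra $V$ of CFT type with $\CC_V\cong\CC$. The operator $L(1)$ preserves each summand, so $L(1)V_1=0$. The integral part of $V$ extends $V_0\ot U$, so it is $C_2$-cofinite.
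\end{proof}

\section{Symplectic fermion orbifolds}

\begin{thm}\label{main} Let $\CC$ be a nondegenerate braided finite tensor category with a Lagrangian or an almost Lagrangian subcategory. Then $\CC$ is braided equivalent to $\CC_V$ for a strongly finite vertex operator algebra $V$.
\end{thm}

\begin{proof} By Lemma \ref{almost}(2), there is an almost Lagrangian subcategory $\EE\cong\Rep(G,z)$. By Proposition \ref{quasi}, $\CC$ is a minimal extension of some $\FF(G,z,\h)$. If $\h=0$, Lemma \ref{almost}(1) and Theorem \ref{ss} apply. So let $\h\ne0$.

Put $H=G/\langle z\rangle$ and $A=SF(\h)\ot N_H$. The diagonal action of $G$ on $A$ is faithful, and $z$ acts as the parity. The algebra
$$V_0=A^G=(SF(\h)_{\bar0}\ot N_H)^H$$
is strongly finite and $\Z$-graded. Let $\EE_0\cong\Rep(G,z)$ be the subcategory of $\CC_{V_0}$ given by Theorem \ref{voa}(4). Then $\EE_0'$ is the category of equivariant $A$-modules.

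Since $N_H$ is holomorphic, \eqref{svn} shows that taking the generalized weight zero space is an equivalence of abelian categories $\EE_0'\cong\Rep(G\ltimes\h,z)$. It sends $A\ot E$ to $E$. Thus $\EE_0$ is almost Lagrangian and $\Ext^1_{\EE_0'}(\1,E)\cong\Hom_G(\h,E)$. By Proposition \ref{quasi}, $\EE_0'\cong\FF(G,z,\h)$ as braided categories. So $\CC$ is a minimal extension of $\EE_0'$, and Theorem \ref{transfer} finishes the proof.
\end{proof}

A symmetric tensor category is Lagrangian in its Drinfeld center. This gives the following.

\begin{coro} The representation category of the Drinfeld double of any finite dimensional triangular Hopf algebra over $\C$ is braided equivalent to $\CC_V$ for a strongly finite $V$.
\end{coro}

\section{Lattice algebras and ribbon structures}

For an invertible object $J$ of a nondegenerate category $\CC$, define $\chi_J$ by $c_{X,J}c_{J,X}=1_J\ot\chi_J(X)$. It is a tensor automorphism of the identity functor. Every such automorphism has this form, because it is a half-braiding on $\1$ and hence an invertible object of $\ZZ(\CC)\cong\CC\bo\ol\CC$. So any two twists on $\CC$ differ by some $\chi_J$.

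We absorb this difference into a shifted lattice algebra \cite{DM}. Shifted lattices are also used in \cite{ER}, to remove a pointed factor. Let $Q$ be a nondegenerate quadratic form on a finite abelian group $P$, with bicharacter $b$. Then $(P,Q)$ is the discriminant form of a positive definite even lattice $\Lambda$ (see \cite{Ni} and \cite[Proposition 8.2]{DNR2}). Given $p_0\in P$, choose a dual lattice vector $\lambda$ representing $-p_0$. Let $V_{\Lambda,\lambda}$ be the vertex algebra $V_\Lambda$ with conformal vector $\omega+\lambda(-2)\1$. It is a $\Z$-graded vertex operator algebra with the same braided module category, and the twist of $p\in P$ is $Q(p)b(p,p_0)$ \cite{DM,ALSW}.

\begin{thm}\label{ribbon} Let $\CC$ be as in Theorem \ref{main}, and let $\theta$ be a ribbon structure on $\CC$. Then $(\CC,\theta)$ is ribbon equivalent to the module category of a simple, self-contragredient, $C_2$-cofinite, $\Z$-graded vertex operator algebra.
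\end{thm}

\begin{proof} Write $\CC=\CC_V$ with $V$ strongly finite. Let $V^+$ be the integral part of $V$, and let $\tau$ be the twist of $\CC_{V^+}$. We first find an invertible $J\in\CC_{V^+}$ such that $\tau\chi_J$ is trivial on the algebra $V$ and induces $\theta$ on $\CC$. This is immediate if $V=V^+$.

Otherwise $V=V^+\oplus V^-$, and $\CC_{V^+}$ is the equivariantization of a braided $\Z/2$-crossed category $\CC\oplus\CC_\sigma$, where $\sigma=e^{2\pi iL(0)}\in\Aut(V)$. For a $V$-module $M$, the operator $e^{2\pi iL(0)}$ is an isomorphism $M\to\sigma(M)$ satisfying the balancing identity. So $e^{2\pi iL(0)}\theta^{-1}$ is a tensor isomorphism from the identity of $\CC$ to $\sigma$.

The isomorphism $\Pic(\CC)\cong\Aut^{br}(\CC)$ sends $\CC_\sigma$ to $\sigma$ \cite{DN1,DN2}. Hence $\CC_\sigma\cong\CC$ as a module category, and $\CC_\sigma$ contains an invertible object. The crossed braiding of this object with itself shows that it is fixed by $\sigma$. It therefore lifts to an invertible $J_1\in\CC_{V^+}$ with $\chi_{J_1}(V^-)=-1$. Then $\tau\chi_{J_1}$ is trivial on $V$, and it induces a twist $\theta\chi_I^{-1}$ on $\CC$ for some invertible $I$. As $\sigma(I)\cong I$, the object $I$ lifts to an invertible $J_2\in\CC_{V^+}$. Take $J=J_1\ot J_2$.

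Choose $n$ with $J^{\ot n}\cong\1$ such that $c_{J,J}=\zeta^{-k}$ and $\tau_J=\zeta^{-l}$ for integers $k,l$, where $\zeta=e^{2\pi i/n}$. Take
$$P=(\Z/n)^2,\qquad Q(u,v)=\zeta^{uv},\qquad p_0=(-1,l).$$
In $\CC_{V^+}\bo\CC_{V_{\Lambda,\lambda}}$, the invertible object $J\bo(1,k)$ has order $n$. Its self-braiding is $\zeta^{-k}\zeta^k=1$, and its twist is $\zeta^{-l}\zeta^k\zeta^{l-k}=1$. The sum $S$ of its powers is thus a simple $\Z$-graded extension of $V^+\ot V_{\Lambda,\lambda}$.

Grade $\CC_{V^+}$ by $\Z/n$, giving $X$ degree $j$ if $\chi_J(X)=\zeta^j$. For such $X$, the object $X\bo(0,-j)$ centralizes $S$ and has twist $\tau_X\zeta^j$. The subgroup $0\times\Z/n$ is isotropic, so inducing these objects to $S$ gives a braided tensor functor $\CC_{V^+}\to\CC_S$. It is fully faithful, since $0\times\Z/n$ meets $\langle(1,k)\rangle$ trivially. The dimensions agree, so it is an equivalence, and it carries $\tau\chi_J$ to the twist of $\CC_S$.

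The image of the algebra $V$ is therefore a simple $\Z$-graded extension $\tilde V$ of $S$ with $\CC_{\tilde V}\cong(\CC,\theta)$. It has finite length over $V^+\ot V_\Lambda$. Since $C_2$-cofiniteness does not involve the conformal vector, $\tilde V$ is $C_2$-cofinite.

Let $D$ be the contragredient of $\tilde V$. By \cite{ALSW} and rigidity, the contragredient functor is $M\mapsto D\ot M^*$, and it preserves twists. Since $\theta$ is ribbon, this says that $\theta_{D\ot M^*}=1_D\ot\theta_{M^*}$ for all $M$. By the balancing identity the simple object $D$ centralizes $\CC$, so $D\cong\tilde V$.
\end{proof}

\section{Algebras with a Lagrangian subcategory}

We now show that symplectic fermions must occur. Once the weight one fields are found, they split off as free fermions do in \cite{GoS}.

\begin{thm}\label{converse} Let $V$ be strongly finite and $\Z$-graded. The following are equivalent.
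\begin{enumerate}
\item[\rm(1)] $\CC_V$ has an almost Lagrangian subcategory $\EE\cong\Rep(G,z)$.
\item[\rm(2)] $V\cong(SF(\h)\ot U)^G$, where $U$ is a holomorphic superalgebra of CFT type, $G\subset Sp(\h)\times\Aut(U)$, and $z$ is the parity.
\end{enumerate}
\end{thm}

\begin{proof} That (2) implies (1) follows from Theorem \ref{voa}(4) and \eqref{svn}. Assume (1). Write $\EE'=\FF(G,z,\h)$, and take $A$ from Lemma \ref{positive}. Let $e_i$ be a basis of $\h$, and write $t=\sum t^{ij}e_i\ot e_j$.

Let $M$ be the equivariant $A$-module corresponding to $X=\bigwedge\h/\bigwedge^{\ge3}\h$. It has a filtration $M\supset M^1\supset M^2\supset0$ with quotients $A$, $A\ot\h$ and $A\ot\bigwedge^2\h$. Right multiplication $X\ot\h\to X$ induces a module map $M\ot\h\to M$, written $v\ot e\mapsto ve$. Let $m\in M$ be an invariant vector of generalized weight zero lifting $\1$. Then $me_i$ and $me_ie_j$ represent $\1\ot e_i$ and $\1\ot e_ie_j$.

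The element $\exp(\ha\sum t^{ij}e_ie_j)$ defines a twist on $\FF(G,z,\h)$. Any other twist differs from it by a central element of $G$ acting trivially on $\h$, and hence on $X$. Comparing with $e^{2\pi iL(0)}$ gives
\begin{equation}\label{L0}
L(0)m=\kappa\sum_{i,j}t^{ij}\,me_ie_j,\qquad\kappa=(4\pi\sqrt{-1})^{-1}.
\end{equation}

Define odd vectors $\psi^i\in A_1$ by $L(-1)m\equiv\sum_i\psi^i_{-1}me_i \pmod{M^2}$. For homogeneous $a\in A$, skew symmetry gives
$$\frac{d}{dx}\,e^{xL(-1)}Y(a,-x)m=e^{xL(-1)}Y(a,-x)L(-1)m\equiv\pm\sum_iY(\psi^i,x)a\ot e_i$$
modulo $M^2$. A derivative has no residue, so $\psi^i_0=0$ on $A$.

Write $\psi^i_1\psi^j=\beta^{ij}\1$. The matrix $\beta$ is antisymmetric. As $M$ has no negative weights,
$$\psi^i_0m=\psi^i_1L(-1)m\equiv\sum_j\beta^{ij}me_j\pmod{M^2}.$$
Since $L(1)A_1=0$, the operator $L(1)$ kills the weight one space of $M^2$. Also $M^2\h=0$. Therefore
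$$2L(0)m=L(1)L(-1)m=\sum_i\psi^i_0me_i=\sum_{i,j}\beta^{ij}\,me_je_i.$$
By \eqref{L0}, $\beta=-2\kappa t$, which is nondegenerate.

Thus the $\psi^i$ satisfy \eqref{sf}. Their span is a $G$-module isomorphic to $\h^*\cong\h$, because $\sum\psi^i\ot e_i$ is invariant. Their zero modes vanish on $A$, so \eqref{svn} gives a $G$-equivariant decomposition $A=SF(\h)\ot U$, where $U$ is the commutant. It is simple and of CFT type.

It remains to show that $U$ is holomorphic. By (1), the only simple $A$-module up to parity is $A$. Tensoring with $SF(\h)$ shows that the same holds for $U$. Suppose that $N$ is a nonsplit $U$-module of length two. Then the $A$-module $(SF(\h)\ot\bigwedge\h)\ot N$ has simple top and length $2^{\dim\h+1}$. On the other hand, by Lemma \ref{almost}(1) the object $\bigwedge\h\in\EE'$ is projective in $\CC_V$. It induces a projective $A$-module of length $2^{\dim\h}$ which maps onto $A$. Up to parity, every module with simple top is a quotient of this one, a contradiction.
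\end{proof}

\begin{coro}\label{sixteen} Let $V$ be strongly finite and $\Z$-graded. Suppose that $\CC_V$ has a Lagrangian subcategory $\Rep(\langle z\rangle\ltimes W,z)$ with $W\ne0$. Then $V\cong SF(\h)_{\bar0}\ot U$ for a holomorphic vertex operator algebra $U$. In particular $\CC_V\cong\CC_{SF(\h)_{\bar0}}$.
\end{coro}

\begin{proof} By Lemma \ref{almost}(2) and Theorem \ref{converse}, $V=(SF(\h)\ot U)_{\bar0}$ with $\h\ne0$. So $U$ has integral weights. Suppose that $U_{\bar1}\ne0$. The algebra $SF(\h)_{\bar0}\ot U_{\bar0}$ is an orbifold of $V$, so $U_{\bar0}$ is strongly finite. The category $\CC_{U_{\bar0}}$ has $\sVec$ as a Lagrangian subcategory. It is therefore semisimple of dimension $4$, and is pointed or Ising.

The object $U_{\bar1}$ has twist $1$ and self-braiding $-1$, so its categorical dimension is $-1$. In the Ising case the third simple object would have dimension zero, which is impossible. So the category is pointed, and the self-braiding of each simple object $R$ is an eighth root of unity. The module $R^{\ot8}$ over $U_{\bar0}^{\ot8}$ then generates a symmetric fusion subcategory. By Lemma \ref{positive}, $R$ has positive lowest weight unless $R=U_{\bar0}$. Thus $U_{\bar0}$ is positive, and no object has dimension $-1$. This contradiction shows that $U_{\bar1}=0$.
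\end{proof}

\end{document}
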